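\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cF}{\mathcal F}
\newcommand{\fl}{\mathrm{fl}}
\newcommand{\equi}{\mathrm{equi}}
\newcommand{\sd}{\mathrm{sd}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\hD}{\widehat\Delta}
\newcommand{\tC}{\widetilde C}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\dv}{div}

\title{Equi-dimensionalization over a discrete valuation ring}
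\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Suslin's equi-dimensionalization theorem, with integer coefficients, for affine spaces over a discrete valuation ring with perfect residue field. In particular, the higher Chow groups of such a ring are computed by cycles that are flat over it on every face.

It follows that the Friedlander--Suslin complex of quasi-finite cycles is Nisnevich locally quasi-isomorphic to Bloch's cycle complex on every smooth scheme over $\Z$, or over any Dedekind scheme whose closed points have perfect residue fields.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

A cycle on $X\times\Delta^n$ belongs to Bloch's complex \cite{Bloch} as soon as it meets the faces properly. Over a field, Suslin found that a much stronger condition can be imposed without changing the homology.

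\begin{theorem}[{Suslin \cite[Th.~2.1]{Suslin}}]\label{thm:Suslin}
For an affine scheme $X$ of finite type over a field and $t\ge0$, the cycles on $X\times\Delta^\bullet$ that are equi-dimensional of relative dimension $t$ over $\Delta^\bullet$ form a quasi-isomorphic subcomplex of Bloch's complex $z_t(X,\bullet)$.
\end{theorem}

The case of affine space is what links higher Chow groups to motivic cohomology. Friedlander and Suslin \cite[\S12]{FS} deduced from it that Bloch's complex is locally quasi-isomorphic to a complex of quasi-finite cycles, and Voevodsky \cite{VoevodskyIso} identified the latter with his motivic complex. Another proof of Theorem \ref{thm:Suslin} is due to Kai \cite{Kai}.

Levine \cite{Levine} and Geisser \cite{Geisser} developed Bloch's complex over a Dedekind base. There a new difficulty appears: a cycle, or its intersection with a face, may have a component inside a closed fiber. Such a component is one dimension too large for that fiber, and general position arguments, which work fiber by fiber, do not remove it. The same components prevent one from multiplying cycles; see the introduction of \cite{Xu} for a recent account. Spitzweck \cite{Spitzweck} obtained products in another way, by gluing \'etale and $K$-theoretic constructions. Bloch's complex has since been compared with the slice filtration \cite{BEM} and with non-$\A^1$-invariant motivic cohomology \cite{BK}. These results do not move cycles. As far as we know, the mixed characteristic analogs of the theorems of Suslin and Friedlander--Suslin have remained open. We prove them here.

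\begin{theorem}\label{thm:main}
Let $R_0$ be a discrete valuation ring with perfect residue field. Let $R$ be $R_0$ or, more generally, the local ring of a smooth $R_0$-scheme at a generic point of its special fiber. Then for all $a,q\ge0$ the inclusion
\[ z^q_\fl(\A^a_R,\bullet)\to z^q(\A^a_R,\bullet) \]
is a quasi-isomorphism. If $q\le a$, so is the inclusion
\[ z^q_\equi(\A^a_R,\bullet)\to z^q(\A^a_R,\bullet). \]
(The complexes are defined in \S\ref{sec:complexes}.)
\end{theorem}

\begin{theorem}[Theorem \ref{thm:sheaf}]\label{thm:sheaf-intro}
Let $S$ be a Dedekind scheme whose closed points have perfect residue fields, and let $X$ be smooth over $S$. For every $q\ge0$, the Friedlander--Suslin complex $\Z^{FS}(q)$ and Bloch's complex $z^q(-,\bullet)[-2q]$ are quasi-isomorphic as complexes of Nisnevich sheaves on $X$.
\end{theorem}

Quasi-finite cycles can be pulled back along any morphism of smooth $S$-schemes, and they can be multiplied by taking fiber products. So Theorem \ref{thm:sheaf-intro} provides a model of Bloch's complex over $\Z$ in which both operations are defined on the cycles themselves. No $\A^1$-localization is applied to $\Z^{FS}(q)$. This matters, because Voevodsky's strict homotopy invariance theorem fails over a one-dimensional base \cite{DKO}.

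The proof studies the quotient $C^q=z^q/z^q_\fl$ by induction on $q$. The new ingredient is a Noether normalization that respects the faces of the simplex up to flat cycles. It yields \'etale excision for $C^q$ along closed points of an affine line. Excision and the inductive hypothesis show that the homology of $C^q$ does not change when a variable is adjoined to $R$. For $q\ge2$ this forces it to vanish, because cycles can be contracted near the vertices of a simplex. The last step is modeled on Suslin's use of semi-local simplices and rational contractibility in \cite{SuslinGrayson}.

\subsection{The cycle complexes}\label{sec:complexes}
Throughout, $R$ is a discrete valuation ring with uniformizer $\pi$, residue field $k$ and fraction field $K$. Products are taken over $R$. We write $\tau=(\tau_0,\dots,\tau_n)$ for the barycentric coordinates on $\Delta^n$, and we count $\Delta^n$ among its own faces. The discrete valuation ring $R[x_1,\dots,x_j]_{(\pi)}$ is denoted by $R(x_1,\dots,x_j)$.

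Let $X$ be a smooth $R$-scheme, or a localization or henselization of one. A closed set $W\subset X\times\Delta^n$ satisfies the \emph{face condition} in codimension $q$ if $W_F:=W\cap(X\times F)$ has codimension $\ge q$ in $X\times F$ for every face $F$. Then $(W_F)_k$ has codimension $\ge q-1$ in $X_k\times F$. The \emph{bad locus} $B(W)$ is the union, over all $F$, of the components of $(W_F)_k$ of codimension exactly $q-1$. We call $W$ \emph{flat} if $B(W)=\emptyset$.

If $X$ is smooth of relative dimension $a$ and $t=a-q$, the face condition reads
\begin{equation}\label{eq:face}
\dim(W_F)_K\le t+\dim F,\qquad \dim(W_F)_k\le t+\dim F+1 .
\end{equation}
The summand $1$ can be dropped outside $B(W)$.

Bloch's group $z^q(X,n)$ is free on the integral $W$ of codimension $q$ that satisfy the face condition. For a closed set $Z\subset X_k$, those with $B(W)\subset Z\times\Delta^n$ span a simplicial subgroup $z^q_Z(X,\bullet)$. Put $z^q_\fl=z^q_\emptyset$. Its generators are the $W$ such that every component of every $W_F$ dominates $\Spec R$. Define
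\[ C^q_Z(X)=z^q_Z(X,\bullet)/z^q_\fl(X,\bullet),\qquad C^q(X)=C^q_{X_k}(X),\qquad C^q(R)=C^q(\Spec R). \]
If $t\ge0$, the $W$ whose fibers over $\Delta^n$ all have dimension $\le t$ span the subcomplex $z^q_\equi(X,\bullet)\subset z^q_\fl(X,\bullet)$.

We use intersection theory on smooth $R$-schemes as in \cite[\S20.2]{Fulton}. In particular, a cycle can be pulled back whenever the inverse image of its support has the expected codimension, and this operation is functorial.

\subsection{Plan of the paper}
In \S\ref{sec:prisms} we collect the arguments that work fiber by fiber. They reduce Theorem \ref{thm:main} to the acyclicity of $C^q(R)$. Section \ref{sec:Noether} contains the main construction. In \S\ref{sec:variable} we use it to compare $C^q(R)$ with $C^q(R(x))$. Theorem \ref{thm:main} is proved in \S\ref{sec:proof}, and Theorem \ref{thm:sheaf-intro} in \S\ref{sec:sheaf}.

\section{Prisms and subdivision (preliminary reductions)}\label{sec:prisms}

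\subsection{Conventions}\label{sec:conventions}
From here through \S\ref{sec:variable}, \emph{the field $k$ is infinite}. A property holds for \emph{general} $\lambda\in R^N$ if it holds whenever the images of $\lambda$ lie in certain dense open subsets of $\A^N_K$ and $\A^N_k$. Such $\lambda$ exist, since each coset of $\pi R^N$ is dense in $\A^N_K$.

Every homology class of a simplicial abelian group has a representative whose faces all vanish. Hence an inclusion $A'\subset A$ of simplicial abelian groups is a quasi-isomorphism if every $\alpha\in A_n$ with all $\partial_i\alpha\in A'_{n-1}$ lies in $A'_n+\partial A_{n+1}$. We will use this criterion repeatedly.

\subsection{Prisms}\label{sec:prism}
Let $s$ be the coordinate of $\A^1$. For $0\le j\le n$, let $\theta_j\colon\Delta^{n+1}\to\Delta^n\times\A^1$ be the affine isomorphism that sends the vertex $v_i$ to $(v_i,0)$ if $i\le j$, and to $(v_{i-1},1)$ if $i>j$. The images of faces under the $\theta_j$ will be called \emph{cells}. A cell $P$ projects onto a face $F$ of $\Delta^n$, and either $P\to F$ is an isomorphism or $P=F\times\A^1$.

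We define the face condition, the bad locus and flatness on $X\times\Delta^n\times\A^1$ by using cells in place of faces. If a cycle $H$ satisfies the face condition, then $h(H)=\sum_j(-1)^j\theta_j^*H$ obeys the usual formula
\begin{equation}\label{eq:prism}
\partial h(H)=H|_{s=1}-H|_{s=0}-\sum_i(-1)^ih(\partial_iH).
\end{equation}

\begin{lemma}\label{lem:homotopy}
The pullback $C^q(R)\to C^q(\A^a_R)$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
This is a variant of Bloch's argument \cite[Th.~2.1]{Bloch}. For $p\in R^a$ put
\begin{equation}\label{eq:mu}
\mu_p(x,\tau,s)=(p+s(x-p),\tau).
\end{equation}
Let $P$ be a cell over a face $F$. With $p$ as a variable, \eqref{eq:mu} defines a smooth morphism $\A^a\times\A^a\times P\to\A^a\times F$. Count dimensions over $K$ and over $k$. We find that for $\alpha\in z^q(\A^a,n)$ and general $p$, the cycle $H=\mu_p^*\alpha$ satisfies the face condition, and is flat if $\alpha$ is.

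We have $H|_{s=1}=\alpha$, and $H|_{s=0}$ is pulled back from $\Delta^n$. If $\partial_i\alpha$ is pulled back from $\Delta^{n-1}$, then $\partial_iH=\partial_i\alpha\times\A^1$. By \eqref{eq:prism}, pullback to $\A^a$ is therefore a quasi-isomorphism both for $z^q$ and for $z^q_\fl$.
\end{proof}

Let $\hD^n$ be the semi-localization of $\Delta^n_R$ at the vertices of the special fiber. These schemes form a cosimplicial scheme.

\begin{lemma}\label{lem:weight-one}
The complex $C^1(R)$ is acyclic.
\end{lemma}

\begin{proof}
Let $M'_n=\cO(\hD^n)^\times$, and let $M_n$ be the unit group of the semi-local ring of $\Delta^n_K$ at its vertices. Taking divisors gives $z^1(R,n)=M_n/R^\times$ and $z^1_\fl(R,n)=M'_n/R^\times$. So it suffices to show that $M_\bullet$ and $M'_\bullet$ are acyclic.

A unit $u$ with trivial faces has the form $1+\tau_0\cdots\tau_n g$. Lift $g$ from the face $\tau_{n+1}=0$ to a function $\tilde g$ on the semi-local $(n+1)$-simplex. Then $1+\tau_0\cdots\tau_n\tilde g$ is invertible at all vertices. Its last face is $u$ and its other faces are trivial.
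\end{proof}

\subsection{Subdivision}\label{sec:subdivision}
Let $1\le q\le a$ and $t=a-q$. For a smooth $R$-scheme $Y$ we define two groups
\[ \cE(Y)\subset\cB(Y) \]
of cycles of codimension $q$ on $\A^a\times Y$. A cycle is in $\cE(Y)$ if the fibers of its support over $Y$ have dimension $\le t$. It is in $\cB(Y)$ if they have dimension $\le t$ over $Y_K$ and $\le t+1$ over $Y_k$. Thus $\cE(\Delta^\bullet)=z^q_\equi(\A^a,\bullet)$.

Either condition makes the intersection with a finite correspondence from $Y'$ to $Y$ proper, and the resulting cycle over $Y'$ satisfies the same condition. So $\cE$ and $\cB$ are presheaves with transfers on smooth $R$-schemes. We extend presheaves to localizations and henselizations by taking colimits.

\begin{proposition}\label{prop:equi}
The inclusions $\cE(\Delta^\bullet)\subset z^q_\fl(\A^a,\bullet)$ and $\cB(\Delta^\bullet)\subset z^q(\A^a,\bullet)$ are quasi-isomorphisms.
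\end{proposition}

We apply Kai's subdivision with moving centers \cite{Kai} in both fibers at once. Choose polynomial maps $c^j\colon\A^a\to\Delta^j$ of degree $\le N$ for $j\le n$, where $N\ge n+1$. For a face $F\cong\Delta^j$ of $\Delta^n$, write $c_F$ for the corresponding map $\A^a\to F$.

Consider an $\A^a$-morphism $f\colon\A^a\times\Delta^p\to\A^a\times\Delta^n$, with $p\le n+1$, which is affine-linear on the simplex. Assume that it sends each vertex either to a vertex or to a center $c_F$, and that the faces $F$ that occur are distinct and form a chain. The following is the content of \cite[\S3]{Kai}. We include the argument because our closed sets need not have pure dimension.

\begin{lemma}[Kai]\label{lem:Kai}
Work over a field, and let $e\ge0$. Let $V\subset\A^a\times\Delta^n$ be closed, with $\dim V_F\le e+\dim F$ for all faces $F$. For general centers:
\begin{enumerate}
\item[(i)] $f^{-1}(V)$ satisfies the same inequalities for the faces of $\Delta^p$;
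\item[(ii)] the fibers of $f^{-1}(V)\to\Delta^p$ have dimension $\le e$, provided that either all vertices go to centers or the fibers of $V\to\Delta^n$ have dimension $\le e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $G$ be a face of $\Delta^p$, and let $G^\circ$ be the complement in $G$ of its proper faces. If no vertex of $G$ goes to a center, then $f$ maps $G$ simplicially onto a face, and both assertions are clear over $G^\circ$. Otherwise let $F$, of dimension $j$, be the largest face whose center is the image of a vertex of $G$.

Let $F'$ be the face spanned by $F$ and the vertices of $\Delta^n$ that are images of vertices of $G$. With the centers as variables, $f$ gives a smooth morphism $\{\text{centers}\}\times\A^a\times G^\circ\to\A^a\times F'$. This proves (i).

For (ii), fix a geometric point of $G^\circ$ and all centers except $c^j$. The fiber is the intersection of $V$ with the graph of a map $\A^a\to L$. Here $L$ is a $j$-dimensional affine subspace parallel to $F$, and $L=F$ if all vertices go to centers. Under either hypothesis, $\dim V\cap(\A^a\times L)\le e+j$. In coordinates $Z_i$ on $L$, the graph has equations $Z_i=\gamma C_i(x)+r_i(x)$. The scalar $\gamma\ne0$ and the polynomials $r_i$ are fixed, and $C_1,\dots,C_j$ are the coordinates of $c^j$.

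Impose these equations in turn. The $i$-th one fails to lower the dimension bound only if it holds on a component $T$ of dimension $e+j-i+1$ of the preceding intersection. If $x$ is constant on $T$, then so are $Z_1,\dots,Z_{i-1}$. In that case $Z_i$ is not constant, and the equation cannot hold. Otherwise the powers $1,x_l,\dots,x_l^N$ of some coordinate are linearly independent on $T$, so the equation imposes at least $N+1$ conditions on $C_i$. Thus the constructible subset of $\{\text{centers}\}\times\Delta^p$ where the fiber is too large has codimension $\ge N+1>p$. It does not dominate the space of centers.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:equi}]
Barycentric subdivision $\sd$ is a signed sum of pullbacks along maps $f$ that send all vertices to centers. The classical homotopy $h'$, with $\id-\sd=\partial h'+h'\partial$, is a signed sum of pullbacks along maps $f$ of the general kind above; compare \cite[\S\S2, 4]{Kai}.

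Let $\alpha\in z^q(\A^a,n)$ have all its faces in $\cB(\Delta^{n-1})$. Choose general centers with coefficients in $R$. Apply Lemma \ref{lem:Kai} to the supports of $\alpha$ and of the $\partial_i\alpha$, with $e=t$ over $K$ and $e=t+1$ over $k$. By \eqref{eq:face}, $h'\alpha$ is in $z^q(\A^a,n+1)$, while $\sd\,\alpha$ and $h'\partial\alpha$ are in $\cB(\Delta^n)$. This proves the second assertion. For the first, take $e=t$ in both fibers.
\end{proof}

\section{Noether normalization along the faces}\label{sec:Noether}

Pushing forward along zero sections, we form the \emph{stable} complex
\[ \tC^q_Z(X)=\varinjlim_r\, C^{q+r}_{Z\times0}(X\times\A^r). \]
Its cycles may spread out in the direction of $\A^r$, but their bad loci may not. The goal of this section is the following theorem.

\begin{theorem}\label{thm:stable}
For $a\ge0$, $q\ge1$ and any closed $Z\subset\A^a_k$, the map $C^q_Z(\A^a)\to\tC^q_Z(\A^a)$ is a quasi-isomorphism.
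\end{theorem}

\subsection{Relative Noether normalization}
Noether normalization fails over $R$ in general, but it holds when there is one dimension to spare.

\begin{lemma}\label{lem:Noether}
Let $W$ be an affine $R$-scheme of finite type with $\dim W_K\le d-1$ and $\dim W_k\le d$. Let $I\subset\cO(W)$ be an ideal, and let $R\subset R'$ be an extension of discrete valuation rings. Suppose that $\varphi\colon W_{R'}\to\A^d_{R'}$ is finite on $V(I)_{R'}$. Then $\varphi+b$ is finite for some $b\in I^{\oplus d}$.
\end{lemma}

\begin{proof}
Each of finitely many algebra generators of $\cO(W)$ satisfies a monic equation over $R'[\varphi]$, up to an $R'$-linear combination of elements of $I$. Hence there are $y_1,\dots,y_r\in I$ such that $(\varphi,y)\colon W_{R'}\to\A^{d+r}_{R'}$ is finite.

Suppose $r\ge1$. By the dimension hypothesis, the ideal of the image in $R'[X_1,\dots,X_{d+r}]$ has height $\ge r+1\ge2$. We argue as in Suslin's monic polynomial theorem \cite[Ch.~III, \S3]{Lam}. For a Noetherian ring $A$, passing from an ideal of $A[X]$ to its ideal of leading coefficients does not decrease the height. Iterating, we see that our ideal contains a polynomial whose lexicographic leading coefficient is $1$. For large $e$, this polynomial is monic in $X_{d+r}$ over the ring generated by
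\[ X_i-X_{d+r}^{\,e^{d+r-i}}\qquad(1\le i<d+r). \]
These functions therefore define a finite morphism on $W_{R'}$. The first $d$ of them differ from the components of $\varphi$ by elements of $I$, and the other $r-1$ lie in $I$. Repeat until $r=0$.
\end{proof}

\subsection{Perturbations that respect the faces}\label{sec:perturbation}
Put $t=a-q$. Let $W\subset\A^a\times\A^r\times\Delta^n$ be a reduced closed subscheme that satisfies the face condition in codimension $q+r$, that is, the inequalities \eqref{eq:face}. Write $(x,y,\tau)$ for the coordinates, and let $J=(y_1,\dots,y_r)\subset\cO(W)$. Assume that $B(W)\subset V(J)$.

Let $M$ be the $\cO(W)$-module of tuples $b=(b',b'')$ with
\[ b'\in J^{\oplus a},\qquad b''=(b_0,\dots,b_n),\qquad b_i\in\tau_iJ,\qquad \textstyle\sum_i b_i=0. \]
For $b\in M$, the morphism $(x+b',\tau+b'')\colon W\to\A^a\times\Delta^n$ sends $W_F$ into $\A^a\times F$ for each face $F$. It agrees with the projection on $V(J)$.

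\begin{proposition}\label{prop:perturbation}
There is $b\in M$ with the following properties.
\begin{enumerate}
\item[(i)] The morphism $\psi=(x+b',\tau+b'')$ is finite.
\item[(ii)] For every cell $P$, the set
\[ \{(w,s)\in(W\setminus V(J))\times\Gm\mid(\tau(w)+sb''(w),s)\in P\} \]
has dimension $\le t+\dim P$, both over $K$ and over $k$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $m_1,\dots,m_N$ generate $M$, and put $R'=R(\Lambda_1,\dots,\Lambda_N)$. We first find $b^0\in M$ such that
\[ \varphi=(x,\tau)+b^0+\textstyle\sum_\nu\Lambda_\nu m_\nu \]
is finite over $R'$. List the faces in order of nondecreasing dimension and start with $b^0=0$. Suppose that $\varphi$ is finite on $W_{F'}$ for all $F'$ preceding $F$.

Let $\Sigma$ be the set of vertices of $F$, and put $I=J\prod_{i\in\Sigma}\tau_i$. The set $V(I)\cap W_F$ is the union of $V(J)\cap W_F$ and the $W_{F'}$ for $F'\subsetneq F$, so $\varphi$ is finite on it. Pick $i_0\in\Sigma$. The functions $x$ and $\tau_i$, for $i\in\Sigma\setminus\{i_0\}$, identify $\A^a\times F$ with $\A^d$, where $d=a+\dim F$. Since $q\ge1$, the inequalities \eqref{eq:face} allow us to apply Lemma \ref{lem:Noether} to $W_F$. It gives elements of $I$ whose addition to these $d$ coordinates makes $\varphi$ finite on $W_F$. Complete them to an element of $M$ by setting $b_i=0$ for $i\notin\Sigma$ and solving for $b_{i_0}$. Add this element to $b^0$. The preceding faces are unaffected, because $I$ vanishes on $W_{F'}$ unless $F'\supset F$. After the last face, $\varphi$ is finite.

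By spreading out, $b=b^0+\sum\lambda_\nu m_\nu$ satisfies (i) for general $\lambda\in R^N$. We check that it also satisfies (ii). Work over $K$ or over $k$. For a face $F$, let $T$ be the part of $W\setminus V(J)$ that lies over the open face $F^\circ$. It misses $B(W)$, so $\dim T\le t+\dim F$.

The module $M$ contains the elements with $b_i=-b_j=y_l\tau_i\tau_j$ and all other entries zero. Hence, at each point of $T$, the values of the $m''_\nu$ span the space of directions of $F$. It follows that
\[ T\times\Gm\times\A^N\to T\times F\times\Gm,\qquad(w,s,\lambda)\mapsto(w,\tau(w)+sb''(w),s) \]
is smooth of relative dimension $N-\dim F$. The inverse image of $T\times(P\cap(F\times\Gm))$ thus has dimension $\le t+\dim P+N$. Its fiber over a general $\lambda$ has dimension $\le t+\dim P$.
\end{proof}

\subsection{The homotopy}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
The map is injective, and its cokernel is the colimit of the complexes
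\[ Q_r=z^{q+r}_{Z\times0}(\A^{a+r},\bullet)\big/\bigl(z^q_Z(\A^a,\bullet)+z^{q+r}_\fl(\A^{a+r},\bullet)\bigr). \]
Represent a class in $H_n(Q_r)$ by a cycle $\alpha$ whose faces all vanish in $Q_r$, and let $W$ be its support. Sorting the components of $\partial_i\alpha$, we can write $\partial_i\alpha=\beta_i+\gamma_i$. Here both summands are supported in $W$, the cycle $\beta_i$ lies in $\{y=0\}$, and $\gamma_i$ is flat.

Take $b$ as in Proposition \ref{prop:perturbation}. It has $m=a+n+1$ entries. Define
\begin{align*}
\Phi\colon W\times\A^1&\to\A^a\times\A^r\times\A^m\times\Delta^n\times\A^1,\\
(w,s)&\mapsto\bigl(x+sb',\ (1-s)y,\ s(1-s)b,\ \tau+sb'',\ s\bigr).
\end{align*}
Over $s\ne1$ one recovers $y$ and $sb$, and hence $x$ and $\tau$, from these coordinates. So $\Phi$ is a closed immersion there. Over $s\ne0$ one recovers $(1-s)b$, and hence the finite morphism $\psi$. Therefore $\Phi$ is finite, and we may put
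\[ H=\Phi_*(\alpha\times\A^1). \]

Let $\Gamma\subset W$ be closed, and let $P$ be a cell over a face $F$. We bound the dimension of the part of $\Gamma\times\A^1$ that $\Phi$ sends over $P$. Inside $(W\setminus V(J))\times\Gm$, it has dimension $\le t+\dim P$ in both fibers by Proposition \ref{prop:perturbation}(ii). Outside this open set $\Phi$ does not change $(\tau,s)$. So the remainder lies in $\{(w,s)\in\Gamma\times\A^1\mid(\tau(w),s)\in P\}$, which is isomorphic to $\Gamma_F\times_FP$. We conclude:
\begin{equation}\label{eq:estimate}
\begin{gathered}
\Phi(\Gamma\times\A^1)\text{ satisfies the face condition,}\\
\text{and its bad locus lies in }\Phi(B(\Gamma)\times\A^1).
\end{gathered}
\end{equation}
Since $y$ and $b$ vanish on $B(W)$, the cycle $h(H)$ belongs to $z^{q+r+m}_{Z\times0}(\A^{a+r+m},n+1)$.

We compute its boundary in $Q_{r+m}$ by \eqref{eq:prism}. The cycle $H|_{s=0}$ is the image of $\alpha$. The cycle $H|_{s=1}=\psi_*\alpha$ lies on $\A^a\times0\times\Delta^n$, so it vanishes in $Q_{r+m}$. For the remaining faces, write $b_i=\tau_iu_i$ with $u_i\in J$. Then $\Phi^*\tau_i=\tau_i(1+su_i)$, and the projection formula gives
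\[ \partial_iH=\Phi_*(\beta_i\times\A^1)+\Phi_*(\gamma_i\times\A^1)+\Phi_*\bigl(\dv(1+su_i)\cdot(\alpha\times\A^1)\bigr). \]
The first term is $\beta_i\times\A^1$, and $h$ takes it into $z^q_Z(\A^a,n)$. The second term is flat by \eqref{eq:estimate}. The third is flat by Proposition \ref{prop:perturbation}(ii), because $1+su_i$ can vanish only inside $(W\setminus V(J))\times\Gm$. Hence the image of $\alpha$ in $Q_{r+m}$ is a boundary.
\end{proof}

\section{Adjoining a variable}\label{sec:variable}

\subsection{Excision}
The advantage of the stable complex is that \'etale neighborhoods of $Z$ in $X$ embed into $X\times\A^m$ and can be deformed there.

\begin{lemma}\label{lem:excision}
Let $X$ be smooth and affine over $R$, and let $Z\subset X_k$ be closed and reduced. Let $e\colon X'\to X$ be an affine \'etale morphism with $e^{-1}(Z)\cong Z$. Then $e^*\colon\tC^q_Z(X)\to\tC^q_Z(X')$ is a quasi-isomorphism. Consequently the same holds for the henselization $X^h\to X$ along $Z$.
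\end{lemma}

\begin{proof}
Let $\mathfrak a\subset\cO(X)$ be the ideal of $Z$. Choose generators $u_1,\dots,u_m$ of the $\cO(X)$-algebra $\cO(X')$ that lie in $\mathfrak a\cO(X')$. They define a closed immersion $\iota\colon X'\to X\times\A^m$ with $\iota(Z)=Z\times0$. We suppress the factor $\A^r\times\Delta^n$ from the notation. Both homotopies below consist of a smooth pullback followed by a closed immersion, and they leave $(\tau,s)$ unchanged. So they respect the face condition and flatness on every cell.

\emph{Surjectivity.} Let $\alpha'$ represent a class on $X'$. The cycle $e^*\iota_*\alpha'$ is the pullback of $\alpha'$ to $X'\times_XX'\subset X'\times\A^m$ along the second projection. The complement of the diagonal is open and closed and has no point over $Z$, so its contribution is flat. The diagonal contributes the image of $\alpha'$ under $x'\mapsto(x',u(x'))$. The homotopy $(x',su(x'))$ joins this map to the zero section and is constant on $Z$. So $e^*\iota_*\alpha'$ and $\alpha'$ have the same stable class.

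\emph{Injectivity.} Write $u_j=E_j(u)$ with $E_j\in\mathfrak a\cO(X)[U_1,\dots,U_m]$. Put $\delta_s=\det(1-s\,\partial E/\partial U)$. The equations
\[ U=sE(U),\qquad(1+U_0)\,\delta_s=1 \]
define a closed subscheme $\mathcal X\subset X\times\A^{m+1}\times\A^1$ that is \'etale over $X\times\A^1$. Over $s=0$, and over $Z\times\A^1$, it is the zero section. Hence a class $\alpha$ on $X$ is stably equal to the class of its pullback to $\mathcal X_1\subset X\times\A^{m+1}$.

The open set $X''=\{\delta_1(u)\ne0\}\subset X'$ contains $Z$ and admits a closed immersion into $\mathcal X_1$. Both schemes are \'etale over $X$, so this immersion is also open. The rest of $\mathcal X_1$ has no point over $Z$ and contributes a flat cycle. Thus $\alpha$ is stably the pushforward of $(e^*\alpha)|_{X''}$, and it vanishes if $e^*\alpha$ does.

The last assertion follows by passing to the limit. Indeed, a cycle over $X^h$ comes from some $X'$, and the conditions on its intersections with the faces hold on a smaller neighborhood.
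\end{proof}

\subsection{Closed points of the line}
Fix a discrete valuation ring $R_0$ with uniformizer $\pi$ and perfect residue field $k_0$. Consider the local rings of smooth $R_0$-schemes at generic points of their special fibers. Let $\mathcal V$ be the class of those with infinite residue field. If $R\in\mathcal V$, then $R(x)\in\mathcal V$.

\begin{proposition}\label{prop:purity}
Let $R\in\mathcal V$ and $q\ge2$, and let $D$ be a finite set of closed points of $\A^1_k$. Then there are rings $R_z\in\mathcal V$, for $z\in D$, such that $C^q_D(\A^1_R)$ is quasi-isomorphic to $\bigoplus_{z\in D}C^{q-1}(R_z)$.
\end{proposition}

\begin{proof}
By Theorem \ref{thm:stable} and Lemma \ref{lem:excision}, the complex is quasi-isomorphic to $\bigoplus_z\tC^q_z(\Spec\cO_z^h)$, where $\cO_z$ is the local ring of $\A^1_R$ at $z$. Each summand depends only on the $R_0$-algebra $\cO_z^h$.

Write the maximal ideal of $\cO_z$ as $(\pi,f)$. As $k_0$ is perfect, $k(z)$ has a separating transcendence basis over $k_0$. Lift it to $u_1,\dots,u_m\in\cO_z$. The local homomorphism
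\[ R_0(u_1,\dots,u_m)[y]_{(\pi,y)}\to\cO_z,\qquad y\mapsto f, \]
is essentially of finite type and unramified. Both rings are regular of dimension two, so it is essentially \'etale. Let $R_z\in\mathcal V$ be the finite \'etale local extension of $R_0(u_1,\dots,u_m)$ with residue field $k(z)$ obtained by lifting the minimal polynomial of a primitive element. Then $\cO_z^h$ is $R_0$-isomorphic to the henselization of $R_z[y]$ at $(\pi,y)$.

By Lemma \ref{lem:excision}, the summand at $z$ is therefore quasi-isomorphic to
\[ \tC^q_0(\A^1_{R_z})=\tC^{q-1}(\Spec R_z). \]
Apply Theorem \ref{thm:stable} over $R_z$, with $a=0$ and codimension $q-1\ge1$.
\end{proof}

\subsection{Localization}
We need the chain-level form of the Bloch--Levine localization theorem. It extends the construction of \cite{BlochLoc} to a one-dimensional base.

\begin{theorem}[{Levine \cite[Th.~1.9]{Levine}}]\label{thm:Levine}
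Let $U\subset X$ be an open immersion of $R$-schemes of finite type, with $k$ infinite. For each face $F$ of $\Delta^n$, let finitely many irreducible closed sets $T\subset U\times F$ be given, each meeting all faces properly. Then there are formal integral combinations $\Psi_F$ of $R$-morphisms $\Delta^{\dim F}\to F$, and $H_F$ of $R$-morphisms $\Delta^{\dim F+1}\to F$, with
\[ \partial H_F=\Psi_F-\id_F-\textstyle\sum_i(-1)^iH_{\partial_iF}, \]
such that the following holds for each given $T\subset U\times F$.
\begin{enumerate}
\item[(a)] The inverse images of $T$ under the maps in $\Psi_F$ and $H_F$ have the expected dimension and meet all faces properly.
\item[(b)] For the maps in $\Psi_F$, the closures over $X$ of these inverse images meet all faces properly.
\item[(c)] If the closure of $T$ in $X\times F$ meets all faces properly, then (b) also holds for the maps in $H_F$.
\end{enumerate}
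\end{theorem}

\begin{corollary}\label{cor:variable}
Let $q\ge2$, and assume that $C^{q-1}(R')$ is acyclic for all $R'\in\mathcal V$. Then $C^q(R)\to C^q(R(x))$ is a quasi-isomorphism for all $R\in\mathcal V$.
\end{corollary}

\begin{proof}
A generator of $z^q(\A^1_R,n)$ becomes flat or zero over $R(x)$ exactly when its bad locus lies over a finite subset of $\A^1_k$. So we have an exact sequence
\[ 0\to\varinjlim_DC^q_D(\A^1_R)\to C^q(\A^1_R)\to C^q(R(x)). \]
The first term is acyclic by Proposition \ref{prop:purity}. In view of Lemma \ref{lem:homotopy}, it remains to prove that the cokernel is acyclic. The cokernel is $z^q(R(x),\bullet)/(z'+z^q_\fl)$, where $z'$ is spanned by the generators whose closure over $\A^1_R$ satisfies the face condition.

Let $\alpha\in z^q(R(x),n)$ have all its faces in $z'+z^q_\fl$. Spread it out over an open neighborhood $U\subset\A^1_R$ of the generic point of $\A^1_k$. Take $U$ so small that the face condition holds and the flat components of the $\partial_i\alpha$ remain flat. Apply Theorem \ref{thm:Levine} with $X=\A^1_R$ to the following sets: the components of $\alpha$, the components of the $\partial_i\alpha$, and the components of $T_k$ for each flat component $T$ of some $\partial_i\alpha$. The sets of the last kind meet the faces properly because $T$ is flat.

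We find that $\alpha$ is homologous to
\[ \Psi_{\Delta^n}^*\alpha-\textstyle\sum_i(-1)^iH_{\partial_i\Delta^n}^*(\partial_i\alpha). \]
The first term is in $z'$ by (b). The components of $\partial_i\alpha$ that lie in $z'$ pull back into $z'$ by (c). The flat ones pull back to flat cycles, by (a) applied to their special fibers. So the class of $\alpha$ in the cokernel is zero.
\end{proof}

\section{Proof of the quasi-isomorphism}\label{sec:proof}

\subsection{An injectivity lemma}
The next lemma adapts an argument of Voevodsky \cite[\S4]{VoevodskyPST}, \cite[Lect.~11]{MVW} to the base $R$. It needs no assumption on $k$. Part (ii) will be used in \S\ref{sec:sheaf}.

\begin{lemma}\label{lem:injective}
Let $\cF$ be a homotopy invariant presheaf with transfers on smooth $R$-schemes.
\begin{enumerate}
\item[(i)] Identify $\Delta^j$ with $\A^j$. Then $\cF(\hD^j)\to\cF(R(x_1,\dots,x_j))$ is injective.
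\item[(ii)] Suppose that $\cF$ vanishes on the local rings of smooth $R$-schemes at generic points of their special fibers. Then $\cF(\cO^h_{X,x})=0$ for every smooth $X$ and every $x\in X_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U$ be $\hD^j$ or $\Spec\cO^h_{X,x}$. We first prove a statement about curves.

\emph{Claim.} Let $\overline Y$ be finite over $\PP^1_U$, and let $Y'\subset Y\subset\overline Y$ be open. Assume that $Y$ is an affine smooth curve over $U$ with a section $\sigma$, and that $\overline Y\setminus Y'$ has finite fibers over the closed points of $U$. If $\alpha\in\cF(Y)$ vanishes on $Y'$, then $\sigma^*\alpha=0$.

The closed sets $T=\overline Y\setminus Y$ and $T'=\overline Y\setminus Y'$ are finite over $U$, hence semi-local. Let $1_\sigma$ be the canonical section of the line bundle $\cO(\sigma)$ on $\overline Y$. For large $N$ there are sections $g_0$ of $\cO(N)\otimes\cO(\sigma)$ and $g_1$ of $\cO(N)$ that vanish nowhere on $T'$ and satisfy $g_0=1_\sigma g_1$ on $T$. The zero scheme of $(1-s)g_0+s1_\sigma g_1$ is proper over $U\times\A^1$ and lies in the affine scheme $Y\times\A^1$. So it defines a finite correspondence from $U\times\A^1$ to $Y$. Homotopy invariance gives
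\[ \dv(g_0)^*\alpha=\sigma^*\alpha+\dv(g_1)^*\alpha . \]
Both divisors lie in $Y'$, and the claim follows.

(i) We may assume $j\ge1$. Let $\alpha$ be defined on $V=\{f\ne0\}\subset\A^j$ and vanish on $V'=\{fg\ne0\}$, where $f,g\notin(\pi)$. After a polynomial change of coordinates, the reduction of $fg$ is monic in $x_j$ up to a scalar. Apply the claim to $\overline Y=\PP^1_U$, $Y=V\times_{\A^{j-1}}U$, $Y'=V'\times_{\A^{j-1}}U$ and the diagonal section.

(ii) Represent a given element by $\alpha\in\cF(X)$, after replacing $X$ by an \'etale neighborhood of $x$. We may assume that $X$ is affine and \'etale over $\A^d$, that $X$ and $X_k$ are irreducible, and that $d\ge1$, the case $d=0$ being the hypothesis. The base change of $X$ to $R(x_1,\dots,x_d)$ is the spectrum of the local ring at the generic point of $X_k$. So $\alpha$ vanishes on $\{g\ne0\}$ for some polynomial $g\notin(\pi)$. As before, we arrange that the reduction of $g$ is monic in $x_d$.

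The curve $Y_0=X\times_{\A^{d-1}}U$ is \'etale over $\A^1_U$ and has a diagonal section $\sigma$. By Zariski's main theorem it is open in a scheme $\overline Y_0$ finite over $\PP^1_U$. Let $\Gamma$ be the component of the closed fiber of $Y_0$ that meets $\sigma$. We contract the other components of the closed fiber of $\overline Y_0$, as in \cite[\S6.7]{BLR}.

Since $U$ is henselian, there is an effective Cartier divisor $E\subset Y_0$, finite over $U$, whose closed fiber is supported at one point of $\Gamma$. The maps $H^1(\overline Y_0,\cO((N-1)E))\to H^1(\overline Y_0,\cO(NE))$ are surjections of finite modules, so they are bijective for large $N$. Then $\cO(NE)$ has a section that vanishes nowhere on $E$. Together with the canonical section, it defines a morphism $\overline Y_0\to\PP^1_U$ whose polar locus is $E$. This morphism is quasi-finite along $\Gamma$ and constant on each of the other components.

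Let $\overline Y_0\to\overline Y\to\PP^1_U$ be the Stein factorization. The quasi-finite locus embeds in $\overline Y$ as an open subscheme. Choose an affine open neighborhood $Y\subset Y_0$ of $\sigma(U)$ inside this locus, and put $Y'=Y\cap\{g\ne0\}$. The claim applies.
\end{proof}

\subsection{Contraction near the vertices}

\begin{proposition}\label{prop:acyclic}
For every $R\in\mathcal V$ and $q\ge1$, the complex $C^q(R)$ is acyclic.
\end{proposition}

\begin{proof}
The case $q=1$ is Lemma \ref{lem:weight-one}. Let $q\ge2$, and assume the assertion for $q-1$ and all rings in $\mathcal V$. Take $a=q$ in \S\ref{sec:subdivision}, and put
\[ \cQ=\cB/\cE,\qquad\cF_m(Y)=H_m\bigl(\cQ(Y\times\Delta^\bullet)\bigr). \]
The $\cF_m$ are presheaves with transfers. They are homotopy invariant by the usual formal argument \cite[Cor.~2.19]{MVW}. For $R'=R(x_1,\dots,x_j)$, Proposition \ref{prop:equi} and Lemma \ref{lem:homotopy} give natural isomorphisms $\cF_m(R')\cong H_m(C^q(R'))$. So by Corollary \ref{cor:variable} the composite
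\[ \cF_m(R)=\cF_m(\Delta^j)\to\cF_m(\hD^j)\to\cF_m(R(x_1,\dots,x_j)) \]
is bijective. The second arrow is injective by Lemma \ref{lem:injective}(i). Hence the first arrow is bijective.

Now consider the maps
\begin{equation}\label{eq:composite}
\cQ(\Delta^\bullet\times\Delta^0)\to\Tot\cQ(\Delta^\bullet\times\Delta^\bullet)\to\Tot\cQ(\hD^\bullet\times\Delta^\bullet).
\end{equation}
The first is a quasi-isomorphism by homotopy invariance. The second is one by what we have just shown. We prove that the composite is zero on homology.

Let $\alpha\in\cB(\Delta^m)$ have all its faces in $\cE(\Delta^{m-1})$, and let $W$ be its support. The fibers of $W$ over the closed points of $\hD^m$ have dimension $\le1<q$. Choose $p\in R^q$ whose reduction avoids all of them. Then $W$ is disjoint from $\{p\}\times\hD^m$.

Form $H=\mu_p^*\alpha$ on $\A^q\times\hD^m\times\A^1$, with $\mu_p$ as in \eqref{eq:mu}. Its fibers over $s=0$ are empty, and its fibers over $s\ne0$ are isomorphic to fibers of $\alpha$. So $H\in\cB(\hD^m\times\Delta^1)$, where we identify $\A^1$ with $\Delta^1$. For the same reason, its faces $\mu_p^*\partial_i\alpha$ lie in $\cE(\hD^{m-1}\times\Delta^1)$. The total differential of $H$ in the last complex of \eqref{eq:composite} is therefore $\pm\alpha$.

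Thus $\cQ(\Delta^\bullet)$ is acyclic, and so is $C^q(R)$.
\end{proof}

\subsection{End of the proof}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $q=0$ the three complexes coincide. Let $q\ge1$. If $k$ is infinite, the first assertion follows from Proposition \ref{prop:acyclic} and Lemma \ref{lem:homotopy}. The second then follows from Proposition \ref{prop:equi}.

Let $k$ be finite, and let $\ell$ be a prime. Take an infinite tower of finite \'etale local extensions of $R$, each of degree $\ell$ over the preceding one. Its union is a discrete valuation ring with infinite perfect residue field. The complexes commute with this colimit, and pushforward along a finite \'etale extension preserves each of them. So every homology class of the quotient complexes is killed by a power of $\ell$. Using two different primes, we see that the class is zero.
\end{proof}

The last argument also extends Proposition \ref{prop:equi} to finite $k$.

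\section{The sheaf-theoretic variant}\label{sec:sheaf}

Let $S$ be a Dedekind scheme. For a smooth $S$-scheme $Y$, let $z_\equi(\A^q,0)(Y)$ be the group of cycles of codimension $q$ on $\A^q\times Y$ that are quasi-finite over $Y$. The \emph{Friedlander--Suslin complex} is
\[ \Z^{FS}(q)(Y)=z_\equi(\A^q,0)(Y\times\Delta^\bullet)[-2q]. \]
Inclusion and flat pullback give maps
\begin{equation}\label{eq:zigzag}
z_\equi(\A^q,0)(Y\times\Delta^\bullet)\to z^q(\A^q\times Y,\bullet)\leftarrow z^q(Y,\bullet),
\end{equation}
which are natural for \'etale morphisms.

We will use the following known facts.
\begin{enumerate}
\item[(F1)] Over a field, the second map in \eqref{eq:zigzag} is a quasi-isomorphism \cite[Th.~2.1]{Bloch}.
\item[(F2)] Over a field, the first map induces on homology a morphism of homotopy invariant presheaves with transfers. It is a quasi-isomorphism on local rings of smooth schemes \cite[Lect.~17, 19]{MVW}.
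\item[(F3)] For $Y$ smooth over a discrete valuation ring, the map $z^q(Y,\bullet)\to z^q(Y_K,\bullet)$ has kernel $z^{q-1}(Y_k,\bullet)$ and acyclic cokernel \cite[Th.~1.7]{Levine}.
\end{enumerate}

\begin{theorem}\label{thm:sheaf}
Assume that the closed points of $S$ have perfect residue fields, and let $X$ be smooth over $S$. Then both maps in \eqref{eq:zigzag} are quasi-isomorphisms of complexes of Nisnevich sheaves on $X$. In particular,
\[ H^i_{\mathrm{Nis}}(X,\Z^{FS}(q))\cong H^i_{\mathrm{Zar}}(X,z^q(-,\bullet)[-2q])\qquad\text{for all }i. \]
\end{theorem}

\begin{proof}
The last assertion follows from the first, because the Zariski and Nisnevich hypercohomology of Bloch's complex agree \cite[Prop.~3.6]{Geisser}. We may assume $q\ge1$. We must evaluate \eqref{eq:zigzag} on $U=\Spec\cO^h_{X,x}$. If $x$ lies over a generic point of $S$, then (F1) and (F2) apply. Otherwise we may replace $S$ by $\Spec R$, where $k$ is perfect and $x\in X_k$. The second map is a quasi-isomorphism by (F1) and (F3).

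We will use the following consequence of Lemma \ref{lem:injective}(ii).
\begin{enumerate}
\item[($*$)] A morphism of homotopy invariant presheaves with transfers on smooth $R$-schemes is bijective on $U$ if it is bijective on each ring $R'$ that is the local ring of a smooth $R$-scheme at a generic point of its special fiber.
\end{enumerate}

Take $a=q$ in \S\ref{sec:subdivision}, so that $\cE=z_\equi(\A^q,0)$. By Theorem \ref{thm:main} and Proposition \ref{prop:equi}, the map $\cE(\Delta^\bullet_{R'})\to\cB(\Delta^\bullet_{R'})$ is a quasi-isomorphism for every $R'$ as in ($*$). Hence so is $\cE(U\times\Delta^\bullet)\to\cB(U\times\Delta^\bullet)$. It remains to compare $\cB$ with Bloch's complex.

Let $\mathcal G(Y)=z_\equi(\A^q,0)(Y_K)$. Restriction to the generic fiber gives an exact sequence of presheaves with transfers
\[ 0\to\mathcal N\to\cB\to\mathcal G\to\mathcal R\to0. \]
Here $\mathcal N(Y)$ consists of the cycles on $\A^q\times Y_k$ that are equi-dimensional of relative dimension one over $Y_k$. We have a commutative diagram
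\[
\begin{array}{ccccc}
\mathcal N(Y\times\Delta^\bullet)&\to&\cB(Y\times\Delta^\bullet)&\to&\mathcal G(Y\times\Delta^\bullet)\\[2pt]
\big\downarrow{\scriptstyle\nu}&&\big\downarrow{\scriptstyle\beta}&&\big\downarrow{\scriptstyle\gamma}\\[2pt]
z^{q-1}(\A^q\times Y_k,\bullet)&\to&z^q(\A^q\times Y,\bullet)&\to&z^q(\A^q\times Y_K,\bullet).
\end{array}
\]

First let $Y=\Spec R'$. Both fibers of $Y$ are spectra of fields, so $\nu$ and $\gamma$ are quasi-isomorphisms by Theorem \ref{thm:Suslin}. The map $\beta$ is one by Proposition \ref{prop:equi}. With (F3), this shows that $\mathcal R(\Delta^\bullet_{R'})$ is acyclic. By ($*$), $\mathcal R(U\times\Delta^\bullet)$ is acyclic.

Now let $Y=U$. The map $\gamma$ is a quasi-isomorphism by (F2) and ($*$). For $\nu$, consider the flat pullback
\[ z_\equi(\A^{q-1},0)(Y_k\times\Delta^\bullet)\to\mathcal N(Y\times\Delta^\bullet). \]
Its composite with $\nu$ is a quasi-isomorphism for $Y=\Spec R'$ and for $Y=U$, by (F1) and (F2). So the pullback is a quasi-isomorphism for each $\Spec R'$, and by ($*$) also for $U$. Hence $\nu$ is a quasi-isomorphism for $U$. By (F3) and the five lemma, so is $\beta$.
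\end{proof}

\begin{remark}
In contrast with Theorem \ref{thm:Suslin}, Theorem \ref{thm:main} does not extend to all flat affine $R$-schemes. Let $X=\Spec R[x,y]/(y(y-\pi))$, which consists of two affine lines glued along their special fibers. Bloch's complex of $X$ in relative dimension zero is the cokernel of the antidiagonal map
\[ z^0(\A^1_k,\bullet)\to z^1(\A^1_R,\bullet)^{\oplus2}. \]
Its equi-dimensional subcomplex is $z^1_\equi(\A^1_R,\bullet)^{\oplus2}$. So the cone of the inclusion is quasi-isomorphic to $\Z[1]$. We do not know whether Theorem \ref{thm:main} holds for all \emph{smooth} affine $R$-schemes.
\end{remark}

\begin{remark}
Perfectness of the residue field enters only through Proposition \ref{prop:purity}, where it deals with inseparable points of the affine line. The Nisnevich topology enters only through the contraction of components in Lemma \ref{lem:injective}(ii). Whether Theorem \ref{thm:sheaf} holds for the Zariski topology, as it does over a field, is left open.
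\end{remark}

\end{document}
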